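# Smooth Fano hypersurfaces of large dimension are Kähler–Einstein

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth Fano hypersurface of sufficiently large dimension admits a Kähler–Einstein metric, and is K-stable if its degree is at least 3. The bound on the dimension does not depend on the degree. This settles the K-stability conjecture for smooth hypersurfaces in all but finitely many families.

## 1. Introduction

Let $X=(f=0)\subset\mathbb P^{n+1}_{\mathbb C}$ be a smooth hypersurface of degree $d\le n+1$. It is Fano of index $r=n+2-d$. Arezzo, Ghigi and Pirola [AGP] recorded the expectation that every such $X$ is Kähler–Einstein. They proved it for partially diagonal equations, extending Tian's work on Fermat hypersurfaces. For $d\le2$, $X$ is homogeneous. For $d\ge3$ the conjecture says that $X$ is K-stable [XZ, Problem 6].

The conjecture was known for every smooth member in the following cases.

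- $r=1$ (Fujita [F2]); $r=2$, and $n\ge r^3$ (Abban–Zhuang [AZ1, AZ2]).
- $d=3$. This is due to Tian, Y. Liu–C. Xu and Y. Liu for $n=2,3,4$, and to Kong–Shen–Zhao–Zhao and Pan–Wu in general; see [LX, §1.3].
- $d=4$; $d=5$ with $n\le11$; and $n\le2d$ (K. Liu–H. Xu [LX]).

Thus for each $d\ge5$ only finitely many dimensions were known.

**Theorem A.** There is an absolute constant $n_0$ such that every smooth hypersurface of dimension $n\ge n_0$ and degree $3\le d\le n+1$ is K-stable. Hence every smooth Fano hypersurface of dimension at least $n_0$ admits a Kähler–Einstein metric.

**Theorem B.** If $n\ge n_0$ and $3\le d\le n^{1/40}$, the stability threshold satisfies
$$\delta(X)\ \ge\ \frac{n(n+1)}{(n+2-d)(n+d-1)}.$$

The bound is sharp: the right side is the value given by blowing up a generalized Eckardt point [AZ1], and Fermat hypersurfaces have such points. We do not compute $n_0$, and we do not settle the finitely many remaining families.

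**Method.** We replace a valuation by a non-Archimedean polydisc in $X$. A Schwarz-type inequality bounds the expected vanishing order by resultants of the equations of lines through the centre (§3). Direct estimates of these resultants suffice when $d\ge n^{2/3}$ (§4). For smaller $d$ we optimize the polydisc, show that the optimal one is almost linear (§5), and prove a sharp estimate for it (§6).

Several ingredients adapt known ideas: bases compatible with an auxiliary filtration [AZ1], Chebyshev transforms [WN], the resultant formula of [DR], the multiplicity inequality of [dFEM], singular loci of systems of forms [Bi, BR], and prolongation of fundamental forms [GH].

**Reduction.** By [F2, AZ1] we may assume $r\ge3$. Throughout, $n$ is large and $C,c$ denote positive absolute constants. Let $R=\bigoplus R_m$ be the coordinate ring of $X$, and put $N_m=\dim R_m$.

Fix a prime divisor $E$ over $X$, with log discrepancy $A_X(E)$. Put
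$$v=\frac{n}{A_X(E)}\operatorname{ord}_E,\qquad S=\lim_{m\to\infty}\frac{n+1}{mN_m}\max_{\text{bases }(s_i)\text{ of }R_m}\sum_i v(s_i).$$
Then $\delta(X)=\inf_E n(n+1)/(rS)$ [BJ]. By the valuative criterion [F1, Li], $X$ is K-stable if for every $E$
$$S<n(n+1)/r.\tag{1}$$
K-stability gives a Kähler–Einstein metric [CDS, Ti]. Since $n/r\ge1+(d-2)/n$, inequality (1) follows from
$$S-n<d-1+(d-1)(d-2)/n.\tag{2}$$
Theorem B amounts to $S-n\le d-1$.

## 2. Discs

### 2.1. Valued fields

Our valued fields $K\supset\mathbb C$ carry a real valuation $v$, trivial on $\mathbb C$. We write $K^\circ$ for the valuation ring, a bar for reduction, and $\pi^t$ for an element of valuation $t$. The valuation of a polynomial, a series, or a form on a lattice is the infimum of the valuations of its coefficients. A lattice vector is *primitive* if its reduction is nonzero. Lattices are tacitly extended to larger fields.

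To *adjoin generic elements* $t_i$ means to pass to the algebraic closure of $K(t_1,\dots,t_s)$, with an extension of the Gauss valuation.

A derivation $D$ is *contracting* if $v(Dg)\ge v(g)$ for all $g$. The derivations $\partial/\partial t_i$ are contracting on $K(t)$, and so is the extension of a contracting $D$ by $Dt_i=0$.

Contracting derivations remain contracting on algebraic extensions. Indeed, after completion a finite extension is tame. It therefore has an orthogonal basis of products of powers of a unit $\theta$ with separable reduced minimal polynomial and of roots of elements of $K(\theta)$. Each such product $e$ satisfies $v(De)\ge v(e)$.

For contracting $D_1,\dots,D_M$, the *Taylor map* $g\mapsto e^{z_1D_1}\cdots e^{z_MD_M}g$ is a ring homomorphism $K\to K[[z]]$. All coefficients of the image of $g$ have valuation at least $v(g)$.

Let $\xi_1(z),\dots,\xi_M(z)$ be series in $M$ variables with Jacobian determinant $J$ at $0$. Take the coefficients of order $\le m$ of the monomials of degree $\le m$ in $\xi$. After a translation this square matrix is block triangular, and its determinant is
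$$J^{\frac m{M+1}\binom{m+M}M}.\tag{3}$$

**Lemma 2.1.** Let $D_1,\dots,D_M$ be contracting and let $\xi\in K^M$. Let $G_1,\dots,G_M$ be forms in $M$ variables whose coefficients are integral and killed by the $D_i$. If their reductions have no common zero except $0$, then
$$\sum_j \frac{v(G_j(\xi))}{\deg G_j}\le v(\det(D_i\xi_j)).$$

*Proof.* Over the integral constants, the polynomial ring is free over the subring generated by the $G_j$, with a finite homogeneous basis $\{u\}$. The products $uG^\alpha$ of degree $\le m$ are thus an integral basis of the polynomials of degree $\le m$. Applying the Taylor map, the determinant (3) has valuation at least $\sum v(u(\xi)G(\xi)^\alpha)$. The mean of $\alpha_j$ is asymptotic to $m/((M+1)\deg G_j)$. Let $m\to\infty$. ∎

For a homogeneous system of parameters $G$ of a polynomial ring, put $\varrho(G)=v(\operatorname{Res}G)/\prod\deg G_j$.

**Lemma 2.2.** Let $B=K[y]/(G)$ be a graded complete intersection of dimension $e$. Let $F,F'$ be homogeneous systems of parameters of $B$. Let $\{u\},\{u'\}$ be homogeneous bases of $B$ over $K[F]$ and $K[F']$. The determinant of the basis $\{uF^\alpha\}$ of $B_m$ with respect to $\{u'F'^\alpha\}$ has valuation
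$$\frac{m\dim B_m}{e}\bigl(\varrho(G,F)-\varrho(G,F')+o(1)\bigr).$$

*Proof.* Passing through general linear forms, we may assume that $F,F'$ differ only in the last entry. Suppose first that $e=1$. For large $m$, increasing $m$ by $\deg F\deg F'$ multiplies the determinant by the norm of $F^{\deg F'}/F'^{\deg F}$ on $\operatorname{Proj}B$. Poisson's product formula for resultants gives the claim.

In general, filter by monomials in $F_1,\dots,F_{e-1}$. The matrix is block triangular, with blocks given by the case $e=1$ in degrees whose mean is asymptotic to $m/e$. ∎

### 2.2. Discs and their invariants

Choose general coordinates $y_0,\dots,y_{n+1}$. Then $X\cap\{y_0=0\}$ is smooth, and neither $y_0$ nor $\partial f/\partial y_{n+1}$ vanishes identically on the centre of $E$.

A *disc* is a tuple $\varphi=(1,\varphi_1,\dots,\varphi_{n+1})$ of series in $K^\circ[[z_1,\dots,z_n]]$, where $K$ is algebraically closed with value group $\mathbb R$, such that:

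- $f(\varphi)=0$, and the vectors $e_i=\frac{\partial\varphi}{\partial z_i}(0)$ are independent;
- for each $s\in R_m$, both $s(\varphi)$ and its constant term have valuation $v(s)$.

The centre $x=\varphi(0)$ is a generic point of $X$ over $\mathbb C$. Put
$$T=\{y:y_0=0,\ df_x(y)=0\},\qquad T^\circ=T\cap(K^\circ)^{n+2},\qquad \Lambda=\textstyle\bigoplus K^\circ e_i.$$
Let $0\le a_1\le\dots\le a_n$ be the valuations of the elementary divisors of $\Lambda\subset T^\circ$. Put
$$A(\varphi)=\sum a_i,\qquad \bar a=A(\varphi)/n,\qquad \mu=\frac1n\sum|a_i-\bar a|\le2\bar a.$$
Thus $A(\varphi)$ is the valuation of the Jacobian of $(\varphi_1,\dots,\varphi_n)$ at $0$.

Take étale coordinates $t_1,\dots,t_n$ at the generic point of $E=\{t_1=0\}$. The derivations $t_1\partial_{t_1},\partial_{t_2},\dots,\partial_{t_n}$ of $\mathbb C(X)$ are contracting. Their Taylor map, applied to the $y_j/y_0$, gives a disc $\varphi^E$ with $A(\varphi^E)=n$. For any disc, the linear coefficients of $t_j(\varphi)$ have valuation at least $v(t_j)$. The chain rule therefore gives $\bar a\ge1$.

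Take a $\mathbb C$-basis $(s_i)$ of $R_m$. Let $\omega_m(\varphi)$ be the infimum of the valuations of the maximal minors of the coefficient matrix of the series $s_i(\varphi)$. Put
$$S_m(\varphi)=\frac{n+1}{mN_m}\omega_m(\varphi),\qquad S(\varphi)=\liminf_m S_m(\varphi).$$
Clearly $S\le S(\varphi)$.

### 2.3. The equations of lines

Write $f(x+y)=\sum_{k=1}^dF_k(x;y)$, where $F_k$ has bidegree $(d-k,k)$. We often omit $x$. The forms $F_2,\dots,F_d$ on $T$ define the scheme of lines through $x$. These lines are free [Ko, II.3], so this scheme is a smooth complete intersection of dimension $n-d\ge1$. Its homogeneous coordinate ring is a domain.

For a lattice $\Lambda\subset T$, by default that of the disc, put $M_1=0$ and
$$M_k=\frac1{k!}\min_{Z\in\Lambda^{k-1}}v\bigl(\operatorname{Res}_\xi(F_2(Z\xi),\dots,F_k(Z\xi))\bigr),\qquad b_k=k(M_k-M_{k-1}).$$
Here $Z$ is a $(k-1)$-tuple of vectors. In particular $b_2=v(F_2|_\Lambda)$.

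Put $c_k=\frac1{k(k-1)}$ for $2\le k<d$, and $c_d=\frac1{d-1}$. Also put
$$H=\sum_{j=1}^{d-1}\frac1j,\qquad D_k=\sum_{j=2}^k\frac{d-j}j.$$
Since $\sum_{k\ge j}c_k=\frac1{j-1}$, we have
$$\sum c_kM_k=\sum_{k=2}^d\frac{b_k}{k(k-1)},\qquad \sum c_k(k-1)=H,\qquad \sum c_kD_k=d-1-H.\tag{4}$$

**Lemma 2.3.** Let $2\le k\le d$. After adjoining generic elements, there are primitive vectors $y\in\Lambda$ and $\lambda=(\lambda_2,\dots,\lambda_k)$ with the following properties. Here $\mathcal D_1$ is the integral span of the derivations with respect to the new elements.

1. $F_j(y)=0$ for $j<k$, and $v(F_k(y))\ge b_k$.
2. $\mathcal D_1y$ contains a direct summand of $\Lambda$ of corank $k-2$.
3. $\sum\lambda_j\,dF_j(y)$ has valuation at least $b_k$ on $\Lambda$.

*Proof.* Let $Z$ have generic coordinates. It computes $M_k$, and its first $k-2$ vectors compute $M_{k-1}$. By Poisson's formula, $b_k$ is the mean of $v(F_k(Z\xi))$ over the $(k-1)!$ common zeros of $F_2,\dots,F_{k-1}$ with $\xi_{k-1}=1$. These $\xi$ are integral: apply the same formula with a general integral linear form in place of $F_k$, and use the minimality of $M_{k-1}$.

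Choose a zero with value at least the mean, and put $y=tZ\xi$ with $t$ a further generic element. This gives (1).

Over the old residue field, the closure of $\bar y$ is a cone meeting a generic $(k-1)$-dimensional subspace nontrivially. So it has codimension at most $k-2$. In characteristic zero this gives (2).

Since $\mathcal D_1$ is contracting, each $dF_j(y)$ with $j\le k$ has valuation at least $b_k$ on this summand. Choose $\lambda$ so that $\sum\lambda_jdF_j(y)$ vanishes on a complement. This gives (3). ∎

## 3. A Schwarz inequality

Put $\varphi_\tau(z)=\varphi(\pi^\tau z)$. The function $\tau\mapsto S_m(\varphi_\tau)$ is concave, being an infimum of affine functions. Using right derivatives, define
$$\gamma(\tau)=\liminf_m\frac{d}{d\tau}S_m(\varphi_\tau)-(n+H).$$

**Proposition 3.1.** For every disc, $\gamma\ge0$ and
$$S(\varphi)-A(\varphi)+\int_0^\infty\gamma(\tau)\,d\tau\ \le\ \sum c_kM_k.$$

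*Proof.* **Step 1: a basis.** Let $P=K[z]$, $f_k=F_k(\sum z_ie_i)$ and $I_k=(f_2,\dots,f_k)$, with $I_1=0$. After a general change of basis of $\Lambda$, we have $M_k=\varrho(f_2,\dots,f_k,z_k,\dots,z_n)$ for all $k$. Let $\{u\}$ be a homogeneous basis of $P$ over $K[f_2,\dots,f_d,z_d,\dots,z_n]$.

Let $\zeta_i$ be linear forms vanishing at $x$ with $\zeta_i(e_j)=\delta_{ij}$. Put
$$g_k(y)=\sum_{j\le k}y_0^{k-j}F_j(y-y_0x).$$
This form has degree $k$. Since $f(\varphi)=0$, the series $g_k(\varphi)$ has initial form $-f_{k+1}$.

The sequence $(y_0,g_1,\dots,g_{d-1},\zeta_d,\dots,\zeta_n)$ is a system of parameters of $R\otimes K$, with quotient $P/(I_d,z_d,\dots,z_n)$. Hence the products
$$y_0^{\,l}\,u(\zeta)\prod_{k=2}^dg_{k-1}^{\alpha_k}\prod_{i\ge d}\zeta_i^{\eta_i}\tag{5}$$
of degree $m$ form a basis of $R_m\otimes K$. Their initial forms $\pm f^\alpha uz^\eta$ are independent and have degree $m-l+|\alpha|$.

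Together with $f$, this system has $\varrho=M_d$ in the coordinates $(y_0,g_1,\zeta)$. In the original coordinates it therefore has $\varrho=M_d-A(\varphi)$. A system defined over $\mathbb C$ has $\varrho=0$.

The mean order of the basis (5) is asymptotic to $(n+H)m/(n+1)$. So the slope of $S_m(\varphi_\tau)$ at $\tau=\infty$ tends to $n+H$, and $\gamma\ge0$.

Let $W_m$ be $\frac{n+1}{mN_m}$ times the valuation of the wedge product of the initial forms. By Lemma 2.2, the asymptote of $S_m(\varphi_\tau)$ has intercept $W_m-M_d+A(\varphi)+o(1)$. By Fatou's lemma it remains to prove
$$\liminf W_m\le M_d+\sum c_kM_k.\tag{6}$$

**Step 2: a concave function.** Put $B=P/I_d$. Ordering the $f^\alpha$ lexicographically filters $P$, with graded pieces $f^\alpha B$. Each $I_k$ is a step of this filtration. Give $f^\alpha B_j$ the quotient valuation, and let $q(\alpha,j)$ be the valuation of the wedge of its basis $f^\alpha uz^\eta$.

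The wedge of any union of these blocks has valuation at most $\sum q(\alpha,j)$. Equality holds for a homogeneous piece of $P/I_k$ with its quotient valuation.

Consider vectors $\lambda=(\lambda_2,\dots,\lambda_d)$ consisting of some zeros followed by positive numbers. Give $(\alpha,j)$ the mass $\exp(-(j+\sum\alpha_k/\lambda_k)/\vartheta)$, requiring $\alpha_k=0$ where $\lambda_k=0$. We claim that
$$\Phi(\lambda)=\lim_{\vartheta\to\infty}\frac{\sum\text{mass}\cdot q(\alpha,j)}{\vartheta\sum\text{mass}\cdot\dim B_j}$$
exists and is concave in $\lambda$.

At a point of $\operatorname{Proj}B$, complete the dehomogenized $f_2,\dots,f_d$ to local parameters of $\mathbb P^{n-1}$. Lexicographic initial exponents, together with the degree, give a valuation on forms with semigroup $\mathbb N^{d-1}\times\Gamma_B$, where $\Gamma_B$ is an Okounkov semigroup of $B$.

Let $G_0(\alpha,\xi)$ be the largest valuation of a form with exponent $(\alpha,\xi)$ and initial coefficient $1$. Define $G_1$ in the same way, using the norm for which the $f^\alpha uz^\eta$ are orthonormal. Then $G_1$ depends only on $\xi$, and
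$$q(\alpha,j)=\sum_{\deg\xi=j}\bigl(G_0(\alpha,\xi)-G_1(\xi)\bigr).$$
The function $G_0$ is superadditive, and $G_1$ is superadditive up to a constant. Both are bounded above linearly, by Cauchy's estimates. Also $|G_0-G_1|$ grows at most linearly, since multiplication by $z_i$ has a fixed matrix in the basis $\{u\}$.

By [WN, Theorem 1.3], such a superadditive function converges after rescaling to a concave function on the interior of its cone. Apply this to $G_1$, to $G_0$, and to $G_0$ on each face $\alpha_2=\dots=\alpha_k=0$. By superadditivity, the limits of $G_0$ form one concave function $\hat G_0$ on the union of these relative interiors. Equidistribution [KK] and dominated convergence give
$$\Phi(\lambda)=\mathbb E\bigl[\hat G_0(\lambda_2\mathsf e_2,\dots,\lambda_d\mathsf e_d,\xi)-\hat G_1(\xi)\bigr].$$
Here the $\mathsf e_k$ are standard exponential variables, $\xi$ has density proportional to $e^{-\deg\xi}$ on the cone of $\Gamma_B$, and all are independent. This proves the claim.

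**Step 3.** Put
$$\lambda^{(k)}=\bigl(0,\dots,0,\tfrac1{k+1},\dots,\tfrac1d\bigr),\qquad \lambda^*=\bigl(1,\tfrac12,\dots,\tfrac1{d-1}\bigr).$$
Apply Lemma 2.2 to $P/I_k$, comparing $(f_{k+1},\dots,f_d,z_d,\dots,z_n)$ with $(z_k,\dots,z_n)$. The basis attached to the second system has valuations bounded below, and it is orthonormal for $k=1$. Thus
$$\Phi(\lambda^{(k)})\ge M_d-M_k,\qquad \Phi(\lambda^{(1)})=M_d.$$
Averaging the bases (5) with masses $e^{-m/\vartheta}$ gives $\liminf W_m\le\Phi(\lambda^*)$.

Finally, $\sum c_k=1$ and $2\lambda^{(1)}=\lambda^*+\sum c_k\lambda^{(k)}$. Concavity gives $\Phi(\lambda^*)\le2M_d-\sum c_k(M_d-M_k)$, which proves (6). ∎

## 4. Estimates for the resultants

For $0\le\sigma\le n$, let $\varepsilon_\sigma$ be the infimum of those $t$ for which the forms $s$ with $v(s)>t\deg s$ have a common zero locus of dimension at least $\sigma$ in $X$. Then $0=\varepsilon_0\le\dots\le\varepsilon_n<\infty$.

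**Lemma 4.1.** We have $\sum_{\sigma=0}^n\log\frac{1+\varepsilon_\sigma}2\le\log d$. In particular, $\varepsilon_\sigma\le C$ for $\sigma\le0.9n$.

*Proof.* Take $t_\sigma$ slightly less than $\varepsilon_\sigma$. Prime avoidance gives a system of parameters $G_n,\dots,G_0$ of $R$ with $v(G_\sigma)\ge t_\sigma\deg G_\sigma$.

For a homogeneous basis of a graded subspace of $R$, consider $\sum_s e^{-(\deg s+v(s))/\vartheta}$. This sum is least for a basis adapted to $v$, and its least value increases with the subspace. For a basis $\{uG^\alpha\}$ of $R$ it is at most $(d+o(1))\vartheta^{n+1}/\prod(1+t_\sigma)$ as $\vartheta\to\infty$.

Now take the subring $\mathbb C[y_0,\dots,y_n]$. Formula (3) for $\varphi^E$ shows that the mean of $v$ on any basis in degree $m$ is at most $m$. By Jensen's inequality, the sum is at least $(1+o(1))(\vartheta/2)^{n+1}$. Compare the two bounds. ∎

**Lemma 4.2.** If $i\ge1$, $2\le k\le d$ and $\sigma=2i+2k\le n$, then every disc satisfies
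$$M_k\le(D_k+kd/i)\,\varepsilon_\sigma+(k-1)(\bar a+n\mu/i).$$

*Proof.* Let $t>\varepsilon_\sigma$. Choose a $\sigma$-dimensional subvariety $Y\subset X$ on which all forms with $v(s)>t\deg s$ vanish. Let $p\in Y$ be general.

*Singular loci.* On the diagonal, $d_yF_j(p;p)$ is a nonzero multiple of $df_p$. So the locus $d_yF_j=0$ misses the diagonal of $\mathbb P^{n+1}\times\mathbb P^{n+1}$, and therefore has dimension at most $n$. Hence $\{y:d_yF_j(p;y)=0\}$ has codimension greater than $\sigma$ in $\mathbb C^{n+2}$.

*Regular sequences.* We claim that $F_2(p;\cdot),\dots,F_k(p;\cdot)$ is regular on every subspace $V$ of codimension at most $i$. Otherwise their differentials on $V$ are dependent along a set of codimension at most $k-2$. For some $j$, the equation
$$dF_j(y)+\sum_{2\le l<j}\lambda_l\,dF_l(y)=0\quad\text{on }V$$
then defines a set of pairs $(y,\lambda)$ of dimension at least $\dim V-k+2$. This set is a weighted cone, with $\lambda_l$ of weight $j-l$. Setting $\lambda=0$ and imposing the remaining partial derivatives of $F_j$ lowers its dimension by at most $k-2+i$. So $d_yF_j(p;\cdot)$ vanishes in codimension at most $2i+2k-4$, a contradiction.

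*An invariant.* Let $\hat T=\ker(df:\mathcal O_X^{n+2}\to\mathcal O_X(d-1))$, so that $\det\hat T^*=\mathcal O_X(d-1)$. Let $\mathfrak c$ be the resultant of $F_2,\dots,F_k$, viewed as a function of $k-1$ vectors of $\hat T$. It has degree $k!D_k$ in the base point and total degree $\ell=(k-1)k!$ in the vectors. Let $\iota$ be the $(n+1-i)$-th exterior power of the inclusion $\hat T\subset\mathcal O_X^{n+2}$.

The tensor $\mathfrak c(p)^{\otimes i}\otimes\iota(p)^{\otimes\ell}$ is $SL(\hat T_p)$-semistable. To see this, take a basis with weights of sum zero, and let $\Sigma$ be the sum of the $i$ largest weights. By the claim, $\mathfrak c$ is nonzero on the span of all but the $i-1$ heaviest vectors. So it has a nonzero coefficient of weight at most $\ell\Sigma/i$. Also $\iota$ has a nonzero coefficient of weight $-\Sigma$. The Hilbert–Mumford criterion applies.

Hence some invariant of bidegree $(ei,e\ell)$ in $(\mathfrak c,\iota)$ is nonzero at $p$. It defines a form $s$ on $X$ of degree $e(ik!D_k+\ell(d-1))$ with $s(p)\ne0$. So $v(s)\le t\deg s$. Evaluating the invariant at $x$ in a basis of $K^\circ x\oplus\Lambda$ gives
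$$v(s)+e\ell A(\varphi)\ \ge\ ei\,k!\,M_k+e\ell\sum_{j\le n-i}a_j.$$
Use $\sum_{j>n-i}a_j\le i\bar a+n\mu$, and let $t\to\varepsilon_\sigma$. ∎

**Proposition 4.3.** For $k\le\min(d,2n/5)$, every disc satisfies
$$M_k\le D_k+(k-1)\bar a+Ck\log^2n\,(d/n+\mu).\tag{7}$$
Consequently, if $d\le2n/5$, then for an absolute constant $C_1$,
$$\sum c_kM_k\le d-1+H(\bar a-1)+C_1\log^3n\,(d/n+\mu).\tag{8}$$

*Proof.* Put $q=(M_k-(k-1)\bar a)/D_k$ and $Z=k(1+n\mu/d)$. Since $d/6\le D_k\le d\log n$, it suffices to show $q\le1+CZ\log n/n$. Lemma 4.2 gives
$$q\le(1+6k/i)\varepsilon_{2i+2k}+6Z/i.$$
Taking $i=\lfloor n/20\rfloor$ gives $q\le C+CZ/n$. This suffices if $Z\log n\ge n$.

Otherwise we may assume $1\le q\le C$. Then $\varepsilon_\sigma\ge q-CZ/i$ for $\sigma\in\{2i+2k,2i+2k+1\}$. Using $\varepsilon_\sigma\ge0$ for $\sigma\le2k+1$, Lemma 4.1 yields
$$(n+1)\log\tfrac{1+q}2\le\log d+Ck+CZ\log n.$$
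This proves (7). Inequality (8) follows from (4). ∎

For larger $k$ we use a quantitative form of the freeness of general lines.

**Lemma 4.4.** For the lattice $T^\circ$, we have $b_k\le(d-2)n$ for all $k\le d$.

*Proof.* Work over the algebraic closure of $\mathbb C(X)$, and take $y,\lambda$ from Lemma 2.3. Since $A(\varphi^E)=n$, for each $\xi\in T^\circ$ there is a contracting derivation $\partial$ with $\partial x=\pi^n\xi$.

Let $V=\{y_0=0\}\cap(K^\circ)^{n+2}=T^\circ\oplus K^\circ\nu$, where $\nu$ is the last coordinate vector. On $V$ put
$$G_j=dF_j(y),\qquad g(t)=df_{x+ty}=\sum_j G_jt^{j-1}.$$
Writing $F_j$ for $F_j(x;y)$, we have
$$\partial F_j=\pi^nG_{j+1}(\xi)+G_j(\partial y),\qquad G_j(y)=jF_j,\qquad \partial y\in V.$$

Define an integral series $\chi(t)=\sum\chi_ut^u$ as follows. Put $\chi_u=\lambda_{k-u}$ for $u\le k-2$. Choose the later coefficients so that $\chi\cdot g(\nu)$ is a polynomial of degree at most $k-2$; this is possible because $G_1(\nu)$ is a unit. Let $\Theta_s$ be the coefficient of $t^s$ in $\chi g$, and put
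$$\theta_s=v(\Theta_s)+sn,\qquad p_s=\min_{u+j=s+1}v(\chi_uF_j)+sn.$$
Lemma 2.3 gives $\theta_{k-1}\ge b_k+(k-1)n$. For $s\ge k-1$, the identity
$$\sum_{u+j=s+1}\chi_u\,\partial F_j=\pi^n\Theta_{s+1}(\xi)+\Theta_s(\partial y)$$
gives $\theta_{s+1}\ge\min(\theta_s,p_s)$.

We claim that $p_s\ge\theta_{k-1}$ for all $s$. This is clear if all $F_j$ vanish. Otherwise let $u_0$ and $j_0\ge k$ be the first indices minimizing $v(\chi_u)+un$ and $v(F_j)+jn$. Then $p_s$ first attains its minimum at $s_0=u_0+j_0-1$. The sum $\Theta_{s_0}(y)=\sum j\chi_uF_j$ has a unique term of least valuation, so $\theta_{s_0}\le p_{s_0}$. The recursion then forces $\theta_{k-1}\le p_{s_0}$, as claimed.

It follows that $v(\Theta_s)\ge b_k-(s-k+1)n$ for $s\ge k-1$. Since some $\chi_u$ with $u\le k-2$ is a unit, also $v(F_j)\ge b_k-(j-2)n$.

Suppose $b_k>(d-2)n$. Then the line $\bar x+t\bar y$ lies in $X$, so the components $\bar g_e$ of $\bar g$ have no common root. Moreover $\bar\chi\bar g_e\equiv P_e\pmod{t^{k+d-2}}$ with $\deg P_e\le k-2$, and $\bar\chi\bar g_\nu=P_\nu$. The polynomial $P_\nu\bar g_e-P_e\bar g_\nu$ has degree less than $k+d-2$, so it vanishes. Hence $\bar\chi\bar g_e=P_e$ for all $e$.

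Thus $\bar\chi$ is a nonzero polynomial, and every $\bar g_e$ has degree less than $d-1$. This makes $\bar y$ a singular point of $X\cap\{y_0=0\}$, a contradiction. ∎

**Proof of Theorem A for $d\ge n^{2/3}$.** Use $\varphi^E$, for which $\bar a=1$ and $\mu\le2$. If $d\le2n/5$, Proposition 3.1 and (8) give $S-n\le d-1+C\log^3n$. This implies (2).

Otherwise put $k_0=\lfloor2n/5\rfloor$. The resultant transforms by $\det^{k!}$, so $M_k(T^\circ)\le M_k\le M_k(T^\circ)+n$. For $k>k_0$, Lemma 4.4 therefore gives
$$M_k\le M_{k_0}+n+dn\sum_{j=k_0+1}^k\frac1j.$$
With (7) and Proposition 3.1 we obtain
$$S\le n+d+dn\Bigl(\frac1{k_0}-\frac1d\Bigr)+C\log^3n\le\frac72d+C\log^3n.$$
Since $(n+1)^2\ge4r(d-1)$, we have $n(n+1)/r\ge4d-8$. So (1) holds. ∎

## 5. Optimal discs

From now on $d\le n^{2/3}$. Put $L=n^{1/40}$ if $d\le n^{1/40}$, and $L=\log^4n$ otherwise. Define
$$\Psi(\varphi)=S(\varphi)-A(\varphi)-L(\bar a-1).$$
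By Proposition 3.1 and (8), $\Psi$ is bounded above, and $\bar a$ is bounded wherever $\Psi$ is bounded below.

### 5.1. Existence

Write $\psi\succeq\varphi$ if $S_m(\psi)\ge S_m(\varphi)$ for all $m$. Call $\varphi$ *optimal* if $\Psi(\psi)\le\Psi(\varphi)$ whenever $\psi\succeq\varphi$.

We argue as in Ekeland's variational principle. Starting from $\varphi^0=\varphi^E$, choose $\varphi^{j+1}\succeq\varphi^j$ with $\Psi(\varphi^{j+1})\ge\sup_{\psi\succeq\varphi^j}\Psi(\psi)-2^{-j}$. In a nonprincipal ultraproduct of their fields, take the elements with $\lim v>-\infty$ modulo those with $\lim v=+\infty$. This is an algebraically closed field $K$ with value group $\mathbb R$.

The coefficientwise limit $\varphi^\infty$ is a disc, since the $A(\varphi^j)$ are bounded. The valuation of each minor passes to the limit. So $\varphi^\infty\succeq\varphi^j$ for all $j$, and $\Psi(\varphi^\infty)\ge\lim\Psi(\varphi^j)$. Hence $\varphi^\infty$ is optimal.

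We now move to a generic centre. Let $K'$ be the algebraic closure of $\operatorname{Frac}K^\circ[[z']]$, with the Gauss valuation. Put $\varphi(z)=\varphi^\infty(z'+z)$. This is the Taylor expansion of $x=\varphi^\infty(z')$ for the commuting contracting $K$-derivations $\partial_i=\partial/\partial z_i'$.

The minors of $\varphi$ are series whose coefficients are integer combinations of minors of $\varphi^\infty$. So $\varphi\succeq\varphi^\infty$. Also $A(\varphi)\le A(\varphi^\infty)$. Thus $\varphi$ is optimal, and
$$S-n\le\Psi(\varphi).\tag{9}$$
We fix this disc for the rest of the paper.

### 5.2. Exponents

Suppose that, for some disc $\psi$, the valuation of $s(\psi)$ is attained by a coefficient for every $s\in R_m\otimes K$ and every $m$. This always holds for $\psi_\tau$ with $\tau>0$. By Gaussian elimination, the reductions of the integral series $s(\psi)$ form a space $\bar R_m\subset\bar K[[z]]$ of dimension $N_m$.

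Fix a monomial order refining a positive weight, by default the degree. Let $\Gamma_m$ be the set of smallest exponents of nonzero elements of $\bar R_m$. These sets form a graded semigroup $\Gamma$, with $0\in\Gamma_1$ and $\#\Gamma_m=N_m$. For $\psi_\tau$, the right derivative of $\omega_m(\psi_\tau)$ is $\sum_{\alpha\in\Gamma_m}|\alpha|$.

Suppose the mean of $|\alpha|/m$ on $\Gamma_m$ is bounded along a subsequence. Since $N_m\asymp m^n$, the semigroup then has full rank, its Okounkov body is compact, and $\Gamma_m/m$ equidistributes in that body [KK].

Let $(t,\alpha)$ be a random point of the cone of $\Gamma$, with density proportional to $e^{-t}$. Put
$$\beta_i=\mathbb E\alpha_i=\lim_m\frac{n+1}{mN_m}\sum_{\alpha\in\Gamma_m}\alpha_i.$$
For $p\in\Gamma_m/m$, translation by $s(1,p)$ maps the cone into itself and multiplies mass by $e^{-s}$. Hence
$$\beta_i\ge p_i.\tag{10}$$

We also need a refinement. Let $p,q\in\Gamma_1$ with $p_i>q_i$. Let $U$ be a subset of the cone with at least half its mass in $\{\alpha_i\le B\}$, where $B\ge1$. Then for $s\ge1$,
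$$\mathbb P\bigl((U+s(1,p))\cup(U+s(1,q))\bigr)\ge e^{-s}\Bigl(1+\frac1{4B}\Bigr)\mathbb P(U).\tag{11}$$
Indeed, some strip $u\le\alpha_i<u+1$ carries at least $1/(4B)$ of the mass of $U$. The $p$-translate of $U\cap\{\alpha_i\ge u\}$ and the $q$-translate of $U\cap\{\alpha_i<u+1\}$ are disjoint.

**Lemma 5.1.** For an optimal disc $\psi$, the valuations above are attained. In any formal coordinates on $\bar K[[z]]$, and for any order refining positive weights $w_i$,
$$\sum w_i(\beta_i-1)\le\frac Ln\sum w_i.\tag{12}$$

*Proof.* Optimality gives $S(\psi_\tau)-S(\psi)\le(n+L)\tau$. By concavity, the semigroup of $\psi_\tau$ has $\sum\beta_i\le n+L$. By (10), the valuation of $s(\psi_\tau)$ is attained in order at most $(n+L)m$. Letting $\tau\to0$ gives the same for $\psi$.

Formal coordinate changes lift to $K^\circ[[z]]$ and preserve $A$ and $S_m$. Take a finitely generated subsemigroup $\Gamma'\subset\Gamma$, and lift its generators to sections of valuation $0$. Substitute $z_i\mapsto\pi^{\tau w_i}z_i$ with $\tau$ small. The generator with exponent $\alpha$ acquires valuation $\tau\,w\cdot\alpha$.

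Completing products of generators to an orthonormal basis shows that $\omega_m$ increases by at least $\tau\sum_{\Gamma'_m}w\cdot\alpha$. Meanwhile $A$ increases by $\tau\sum w_i$. Apply optimality, and let $\Gamma'$ exhaust $\Gamma$. ∎

### 5.3. The optimal disc is almost linear

By Lemma 5.1, the coefficient vectors of $\varphi^\infty$ span a lattice $\mathcal H\subset(K^\circ)^{n+2}$. Those of $\varphi$ span its extension to $K'$. Let $0=h_1\le\dots\le h_{n+2}$ be the valuations of its elementary divisors. Since $\mathcal H\supset K'^\circ x\oplus\Lambda$, we have $h_{i+1}\le a_i$.

Let $n-\rho$ be the dimension of the image of $\Lambda$ in $\bar{\mathcal H}$.

**Lemma 5.2.** We have $\rho+1\le CL^4$. The set $\Gamma_1$ of $\varphi$ consists of $0$, of $n-\rho$ exponents of degree $1$, and of $\rho+1$ exponents of degree $2$.

*Proof.* Let $\theta_j\in\bar K'$ be the coordinates of $\bar x$ in a basis of $\mathcal H$ defined over $K$. Their Taylor series $\mathsf T\theta_j$ form a basis of $\bar R_1$.

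If $t_1,\dots,t_n\in\bar K'$ satisfy $\det(\partial_it_j)\ne0$, we may replace the $\partial_i$ by the commuting derivations dual to the $t_i$. This is the coordinate change $z_i=\mathsf Tt_i-t_i$.

*Quadratic terms.* Choose $t_1,\dots,t_{n-\rho}$ among the $\theta_j$. Then $\bar R_1$ contains $z_1,\dots,z_{n-\rho}$ and involves no other variable. Give these variables weight $1$, and the others a tiny weight. By (10) and (12), $\beta_i\ge1$ for $i\le n-\rho$, and
$$\sum_{i\le n-\rho}(\beta_i-1)\le L+1.$$
If $z_j^2$ is an initial monomial of $\bar R_1$, then $\beta_j\ge2$. If $z_iz_j$ is one, with $i\ne j$, apply (11) to it and $z_j$, taking $U$ to be the whole cone and $B=2\beta_i$. This gives $\beta_j\ge1+c/L$.

So at most $CL^2$ variables occur in quadratic initial monomials. Hence the space $\mathrm{II}$ of quadratic initial forms of $\bar R_1$ has dimension $q\le CL^4$.

*Higher terms.* Let $U\subset\bar R_1$ consist of the elements of order at least $3$. We show $U=0$; the lemma then follows by counting dimensions.

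Define $\nabla_i(\sum c_j\mathsf T\theta_j)=\sum(\partial_ic_j)\mathsf T\theta_j$. Then $\nabla_i=\partial_i-\partial/\partial z_i$, where $\partial_i$ acts on coefficients. So $\nabla_i$ differentiates initial forms, up to sign. If $U\ne0$, the space $\mathrm{III}$ of cubic initial forms is therefore nonzero, and its first partial derivatives lie in $\mathrm{II}$.

Each cubic in $\mathrm{III}$ depends on at most $q$ linear forms, and the partials of at most $q$ cubics span all the partials. So the second partials of $\mathrm{III}$ span a space of dimension $e\le q^2$.

For $\xi$ in the span of the $\partial_i$, we have $\nabla_\xi U\subset U$ exactly when $\xi$ annihilates these second partials. This is also equivalent to $\xi$ killing all entries of the reduced echelon basis of $U$ with respect to the $\mathsf T\theta_j$. Choose $t_1,\dots,t_e$ among these entries. Then $\nabla_iu=0$ for all $i>e$ and all echelon basis vectors $u$.

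Expanding $(\partial/\partial z)^\alpha=(\partial-\nabla)^\alpha$ at $z=0$ now shows that $u\in J^3$ and $\nabla_a\nabla_bu\in J$, where $J=(z_1,\dots,z_e)$. The linear parts of the $\nabla_a\nabla_bu$ span $\langle z_1,\dots,z_e\rangle$.

Give $z_1,\dots,z_e$ weight $1$ and the other variables a tiny weight. After a general linear change of $z_1,\dots,z_e$, and with a suitable order, $z_1^3$ and $z_1,\dots,z_e$ are initial monomials. By (10), $\sum_{i\le e}(\beta_i-1)\ge2$. This contradicts (12), because $Le/n\le CL^9/n$ is small. ∎

Put $\hat A=A(\varphi)+b_2-\sum h_i$. This measures the remaining nonlinearity, which improves the Schwarz inequality as follows.

**Lemma 5.3.** We have $\hat A\ge0$ and $\int_0^\infty\gamma\,d\tau\ge cL^{-20}\hat A$.

*Proof.* The concave function $\omega_1(\varphi_\tau)-(n+2)\tau$ increases from $\sum h_i$ to $A(\varphi)+b_2$. The limit is computed by the minors with columns $x,e_1,\dots,e_n$ and one quadratic coefficient. By Lemma 5.2 its slope is at most $\rho\le CL^4$. So it suffices to prove $\gamma(\tau)\ge cL^{-16}$ wherever the slope is positive.

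At such a $\tau$, the set $\Gamma_1$ of $\varphi_\tau$ contains an exponent of degree at least $3$, or two exponents of degree $2$. It also contains at least $n-\rho$ exponents of degree $1$. We may assume $\gamma(\tau)\le1$. Since $\sum\beta_i=n+H+\gamma(\tau)$, inequality (10) gives $\beta_i\le B:=CL^4$ for all $i$.

Put $Y=|\alpha|-t$. Reduction cannot decrease the dimension of the space of sections of order at least a given number. By (5), $Y$ therefore stochastically dominates
$$Y_\infty=\sum_{k=1}^{d-1}\frac{\mathsf e_k}k-\mathsf e_0,$$
where the $\mathsf e_k$ are independent standard exponential variables. Moreover
$$\gamma(\tau)=\int_{\mathbb R}\bigl(\mathbb P(Y\ge s)-\mathbb P(Y_\infty\ge s)\bigr)\,ds.$$
The sum $\sum\mathsf e_k/k$ is distributed as the maximum of $d-1$ standard exponentials. So, with $p(s)=\frac{d-1}2e^{-s}$,
$$(1-de^{-s})\,p(s)\le\mathbb P(Y_\infty\ge s)\le p(s)\qquad(s\ge0).$$

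Choose $s_0$ with $de^{-s_0}=B^{-2}$, and let $U=\{Y\ge s_0\}$. Then $\mathbb P(U)\ge(1-B^{-2})p(s_0)\ge cB^{-2}$. Each $\alpha_i$ is nonnegative and log-concave, so $\mathbb P(\alpha_i\ge u\beta_i)\le Ce^{-cu}$. Hence half the mass of $U$ lies in $\{\alpha_i\le CB\log B\}$.

If there are two exponents of degree $2$, (11) gives
$$\mathbb P(Y\ge s_0+s)\ge(1+B^{-2})\,p(s_0+s)\qquad(s\ge1).$$
If there is an exponent of degree at least $3$, translating along it gives $\mathbb P(Y\ge s_0+s)\ge e^{-s/2}\mathbb P(U)$, and the same bound follows. Integrating gives $\gamma(\tau)\ge cB^{-4}$. ∎

## 6. A sharp estimate for the optimal disc

Put $b_0=v(f|_{\mathcal H})\ge0$ and $b=\max_{k\ge2}b_k$. Since $b_k$ is a mean of valuations of $F_k$ at points of $\Lambda$, we have $b_k\ge b_0$.

**Proposition 6.1.** For $2\le k\le d$ and $1\le s\le n$,
$$s\,b_k\le(d-1)\sum_{i\le s}a_i+\sum_{i>n-s}a_i+Cd(\rho+k)(b_k-b_0).$$

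*Proof.* Put $N=n+2$ and $\Delta=b_k-b_0$. The *defect* of a submodule of $\mathcal H$ or $\mathcal H^3$ is the codimension of its image in the reduction. Thus $\Lambda$ has defect $\rho+2$. Imposing one linear condition on a finitely generated submodule, or on a free module mapping onto it, raises the defect by at most one.

Take $y,\lambda,\mathcal D_1$ from Lemma 2.3, and consider the bilinear form
$$\mathfrak B_{x,y}=\sum_{j=2}^k\lambda_j\,d_y^2F_j(x;y).$$
Differentiate Lemma 2.3(3) along those $D\in\mathcal D_1$ that kill $\lambda$. This shows that $\mathfrak B_{x,y}(Dy,\cdot)$ has valuation at least $b_k$ on $\Lambda$. Require in addition that it vanish on $\rho+2$ vectors which, together with $\Lambda$, generate $\mathcal H$. We obtain a submodule $\Lambda'\subset\mathcal H$ of defect at most $C(\rho+k)$ such that $\mathfrak B_{x,y}(\Lambda',\mathcal H)$ has valuation at least $b_k$.

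Let $y'$ be a generic element of $\Lambda'$. Let $\xi$ be $(x,y,y')$ plus a generic element of $\pi^\Delta\mathcal H^3$. The polarization of $f$ has valuation $b_0$ on $\mathcal H$. So $\mathfrak B_{x,y}(y',\cdot)$, evaluated at $\xi$, still has valuation at least $b_k$ on $\mathcal H$.

Apply to $\xi$ the integral span of the $\partial_i$ and of the derivations in all the new generic elements. The image lies in $\mathcal H^3$, because $\mathcal H$ is defined over $K$. It has defect at most $C(\rho+k)$, by triangularity in $(x,y,y')$.

The same holds after restricting to derivations that kill $\lambda$, and this smaller image still contains $\pi^\Delta\mathcal H^3$. So there are $3N$ contracting derivations killing $K$ and $\lambda$ with
$$v(\det(D_i\xi_j))\le3\sum h_i+C(\rho+k)\Delta.\tag{13}$$

Choose a basis $\epsilon_i$ of $(K^\circ)^N$ with $\mathcal H=\bigoplus K^\circ\pi^{h_i}\epsilon_i$, and let $Y_i$ be the dual coordinates. Regard $(x,y,y')$ now as variables, and consider the following $3N$ forms:

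- $Y_i(y-tx)$ and $Y_i(y'-x)$ for $i\le N$, where $t\in\mathbb C$ is general;
- $Y_i(x)$ for $i>s+1$;
- $\mathfrak B_{x,y}(y',\nu_l)$ for $0\le l\le s$, where $\nu_l$ is a general integral combination of $\epsilon_1,\dots,\epsilon_{N-l}$.

Their reductions have no nontrivial common zero. Indeed, on $y=tx$, $y'=x$ the last forms are unit multiples of $df_x(\nu_l)$. Since $X$ is smooth, $N-l$ independent partial derivatives of $f$ cut out a cone of dimension $l$. So $df_x(\nu_s),\dots,df_x(\nu_0)$ successively cut the remaining $(s+1)$-dimensional space down to the origin.

At $\xi$, each linear form with index $i$ has valuation at least $h_i$. The last forms have degree $d-1$ and valuation at least $\max(0,b_k-h_{N-l})$. Lemma 2.1 and (13) give
$$\frac1{d-1}\sum_{l=1}^s(b_k-h_{N-l})\le\sum_{i\le s+1}h_i+C(\rho+k)\Delta.$$
Finally use $h_1=0$ and $h_{i+1}\le a_i$. ∎

**Lemma 6.2.** We have $b-b_0\le2d^5(b-b_2+\hat A)$.

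*Proof.* Some quadratic coefficient of $\varphi$ pairs with $df_x$ to valuation $b_2$. So there is $\nu\in\mathcal H\cap\{y_0=0\}$, defined over $K$, with $t:=v(df_x(\nu))\le b_2$.

The lattice $\mathcal L$ spanned by $x,\Lambda,\nu$ has colength $\kappa=A(\varphi)+t-\sum h_i$ in $\mathcal H$. In particular $\pi^\kappa\mathcal H\subset\mathcal L$. Put
$$\Delta=b-t+\kappa=b-b_2+\hat A,\qquad g(y,s)=f\Bigl(x+\pi^\kappa\bigl(\textstyle\sum y_ie_i+s\nu\bigr)\Bigr).$$

In the coordinates $(y,s)$, the map $(z,s)\mapsto\varphi(\pi^\kappa z)+\pi^\kappa s\nu$ is integral and tangent to the identity. So it has an integral formal inverse. Hence $g=0$ is formally a graph $s=Q(y)=Q_2+Q_3+\cdots$ with $Q$ integral. Since $\varphi$ is a contracting Taylor expansion and $\nu$ is constant, we also get
$$v(g)\ge v(g(0,s)),\qquad v\bigl(g_s(y,Q(y))\bigr)\ge t,$$
where $g_s=\partial g/\partial s$.

Factor $g=(s-Q)u$, where $v(u(0))=t+\kappa$. Then $\pi^{k\kappa}f_k\equiv-u(0)Q_k$ modulo $Q_2,\dots,Q_{k-1}$. So the invariant $M_d$ of the integral forms $Q_k$ is
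$$M_d+(d-1)\kappa-(t+\kappa)\sum_{k=2}^d\frac1k\le d\Delta.$$
Their invariant $M_{d-1}$ is nonnegative. Poisson's formula, as in Lemma 2.3, gives an integral $y$ with
$$Q_2(y)=\dots=Q_{d-1}(y)=0,\qquad v(Q_d(y))\le d^2\Delta.$$

The integral series $\sigma^iQ(\sigma y)^j$ with $i+j<d$ have distinct orders $i+dj$ in $\sigma$. They therefore have a triangular maximal minor of valuation at most $d^5\Delta$. By Cramer's rule, the polynomial $g_s(\sigma y,s)$ has valuation at least $t-d^5\Delta$. Setting $\sigma=0$ gives $v(g)\ge t-d^5\Delta$.

Since $\pi^{2\kappa}\mathcal H\subset\pi^\kappa\mathcal L$, we obtain $b_0\ge t-d^5\Delta-2d\kappa$. This proves the lemma. ∎

## 7. End of the proofs

**The case $d\le n^{1/40}$.** Here $d\le L$. Proposition 6.1 with $s=n$, together with Lemmas 5.2 and 6.2, gives
$$b\le d\bar a+\frac{CL^{10}}n(b-b_2+\hat A).$$
By (4), $\sum c_kM_k\le(1-\frac1d)b-\frac12(b-b_2)$. Proposition 3.1 and Lemma 5.3 now give
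$$S(\varphi)-A(\varphi)\le(d-1)\bar a+\frac{CL^{10}}n(b-b_2+\hat A)-\frac{b-b_2}2-cL^{-20}\hat A.$$
Since $L^{30}=o(n)$, the right side is at most $(d-1)\bar a$. By (9),
$$S-n\le(d-1)\bar a-L(\bar a-1)\le d-1.$$
This proves Theorem B, and it proves (2) in this range.

**The case $n^{1/40}<d\le n^{2/3}$.** Here $L=\log^4n$. Put $s=\lfloor n/2\rfloor$. The function $j\mapsto\sum_{i\le j}(\bar a-a_i)$ is concave, vanishes at $0$ and $n$, and has maximum $n\mu/2$. Hence
$$\frac1s\sum_{i\le s}a_i\le\bar a-\frac\mu2,\qquad\frac1s\sum_{i>n-s}a_i\le\bar a+2\mu.$$
By (7), $b_2\le Cd\bar a$. Proposition 6.1 with $k=2$ therefore gives
$$2M_2=b_2\le d\bar a-\frac{d\mu}4+\frac{Cd^2L^4\bar a}n.\tag{14}$$

Repeat the derivation of (8), bounding $M_2$ by a convex combination of (7) and (14). Give (14) the weight $\theta=16C_1\log^3n/d<1$. The term in question is $c_2M_2=b_2/4$, and the bound for $b_2$ supplied by (7) is at least $d$. So the right side of (8) increases by at most
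$$\frac\theta4\Bigl(d(\bar a-1)-\frac{d\mu}4+\frac{Cd^2L^4\bar a}n\Bigr).$$
The terms in $\mu$ cancel, leaving
$$\sum c_kM_k\le d-1+C\log^3n\,(\bar a-1)+\frac{Cd\log^{19}n}{n}\,\bar a.$$
The total coefficient of $\bar a-1$ is less than $L$. Proposition 3.1 and (9) give
$$S-n\le d-1+\frac{Cd\log^{19}n}n.$$
Since $d>n^{1/40}$, this implies (2).

The range $d\ge n^{2/3}$ was treated in §4. This completes the proof of Theorem A. ∎
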